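\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\numberwithin{equation}{section}

\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline{\partial}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\nd}{\operatorname{nd}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title[Non-vanishing and abundance for semi-positive line bundles]
{Non-vanishing and abundance for semi-positive line bundles of arbitrary numerical dimension}
\author{Claude}
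\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 32J25; Secondary 14C20, 32L10, 32U05}
\keywords{Semi-positive line bundles; numerical dimension; abundance; logarithmic forms; Lelong numbers}

\begin{abstract}
We show that abundance follows from non-vanishing for every semi-positive line bundle on a compact K\"ahler manifold. More precisely, such a bundle is abundant if and only if one can choose a non-zero section of a positive power, then another on its reduced zero set, and so on until the zero set is empty. The numerical dimension is arbitrary, and no relation with the canonical bundle is assumed. We also prove that an effective divisor which is semi-ample on its support is abundant as soon as it carries a semi-positive singular metric with zero Lelong numbers. If the map defined on the support has fibres of the expected dimension, the divisor is semi-ample. This extends a theorem of Koike from numerical dimension one to all numerical dimensions. The main tool is a functorial construction of logarithmic forms with prescribed residues.
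\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a connected compact K\"ahler manifold of dimension $n$. A holomorphic line bundle $L$ on $X$ is \emph{semi-positive} if it has a $C^\infty$ Hermitian metric with semi-positive Chern curvature. Every semi-ample line bundle has this property, and we ask to what extent the curvature condition alone forces $L$ to come from a fibration. The relevant invariants are the Iitaka dimension $\kappa(L)$ and the numerical dimension
\[
\nd(L)=\max\{k\mid c_1(L)^k\neq0\ \text{in}\ H^{2k}(X,\mathbb R)\}.
\]
For nef $L$ one has $\kappa(L)\le\nd(L)$, and $L$ is called \emph{abundant} if equality holds.

If $\nd(L)=n$, a semi-positive $L$ is big \cite{De85}. If $\nd(L)=0$, it is flat, and it is abundant exactly when it is torsion. The case $\nd(L)=1$, for the line bundle $L=[D]$ of an effective divisor $D$, is tied to the neighborhood theory of Ueda \cite{U} and to Brunella's work \cite{B}. Following \cite{Ko22,Ko24}, Koike \cite{Ko} proved that such an $L$ is semi-positive if and only if it is unitary flat near the support $Y$ of $D$. He deduced that semi-positivity and semi-ampleness are equivalent when $L|_Y$ is torsion \cite[Theorem 1.2]{Ko}. His proof uses the Levi-flatness of the level sets of the norm of the canonical section, which is special to numerical dimension one.

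For $1<\nd(L)<n$, the results we know of concern adjoint bundles. There, Demailly--Hacon--P\u aun \cite{DHP} and Gongyo--Matsumura \cite{GM} used semi-positive metrics to extend sections from divisors, and a general numerical semi-ampleness theorem has been announced in \cite{OA}. For arbitrary line bundles, abundance can fail. For example, the anti-canonical bundle of the blow-up of $\mathbb P^2$ at nine points of a smooth cubic is always semi-positive \cite{CFSTZ}, but it has Iitaka dimension zero when its restriction to the cubic is not torsion. In this example the failure is visible on an analytic subset where no positive power of $L$ has a non-zero section. Our first theorem says that this is the only way in which abundance can fail.

Analytic subsets carry their reduced structure and may be reducible. For a non-zero section $t$ of a line bundle on an analytic subset $Z$, let $Z^t$ be the union of the irreducible components of $Z$ on which $t\not\equiv0$, and put
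\[
Z(t)=\{x\in Z^t\mid t(x)=0\}.
\]
A \emph{complete chain of length $k$} for $L$ on $Z$ is a sequence of non-zero sections $t_i\in H^0(Z_i,L^{m_i})$, with $m_i>0$ and $0\le i\le k$, such that
\[
Z_0=Z,\qquad Z_{i+1}=Z_i(t_i),\qquad Z_{k+1}=\emptyset .
\]
The section $t_i$ is not required to extend beyond $Z_i$.

\begin{theorem}\label{thm:chain}
Let $L$ be a semi-positive line bundle on a connected compact K\"ahler manifold $X$. Then the following conditions are equivalent:\\
$(i)$ $L$ is abundant.\\
$(ii)$ There is a complete chain for $L$ on $X$.\\
Moreover, every complete chain for $L$ on $X$ has length $\nd(L)$.
\end{theorem}

Two consequences follow. The first is an analogue for abundance of the criterion for ampleness by sections on subvarieties. In the second, $\kappa(Y,L|_Y)$ is the largest dimension of the image of a map defined by $H^0(Y,L^m)$, $m>0$.

\begin{corollary}\label{cor:nv}
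A semi-positive line bundle $L$ on a connected compact K\"ahler manifold $X$ is abundant in each of the following cases:\\
$(i)$ For every non-empty analytic subset $Z\subset X$, there is $m>0$ with $H^0(Z,L^m)\ne0$.\\
$(ii)$ $L=[D]$ for a non-zero effective divisor $D$ with support $Y$, and $\kappa(Y,L|_Y)=\nd(L)-1$.
\end{corollary}

When the restriction to the support is semi-ample, the smoothness of the metric can be dropped.

\begin{theorem}\label{thm:restr}
Let $D\neq0$ be an effective nef divisor with support $Y$ on a connected compact K\"ahler manifold $X$ of dimension $n$, and put $k=\nd([D])$. Assume that $[eD]|_Y$ is globally generated for some $e>0$, and let $f\colon Y\to\mathbb P^N$ be the associated map. Consider the following conditions:\\
$(i)$ $[D]$ is semi-positive.\\
$(ii)$ $[D]$ has a singular Hermitian metric whose curvature current is semi-positive and has zero Lelong number at every point.\\
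$(iii)$ $[D]$ is abundant.\\
$(iv)$ $[D]$ is semi-ample.\\
Then $(ii)$ implies $(iii)$. If all fibres of $f$ have dimension at most $n-k$, then the four conditions are equivalent.
\end{theorem}

For $k=1$ the assumption on the fibres is automatic, and the equivalence of $(i)$ and $(iv)$ is \cite[Theorem 1.2]{Ko}. For projective $X$, it is known that $(iii)$ implies $(ii)$ \cite{Ru}. Thus, on a projective manifold, $(ii)$ characterizes abundance among all effective nef divisors that are semi-ample on their support.

The extension theorems available for adjoint bundles do not apply to sections of $L^m$. We lift differential forms instead. A $(k-1)$-form on the zero divisor of a section, with values in $L^m$ and annihilated by the curvature, turns out to be the residue of a logarithmic $k$-form with the same property (Proposition \ref{prop:key}). A suitable normalization makes this form compatible with all pull-backs, so the construction can be iterated on singular and reducible spaces. A complete chain then yields at least $\binom{m-1}{k}$ independent $k$-forms with values in $L^m$, and their ratios define the fibration.

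Several ingredients have earlier sources. The representation of cohomology classes by such forms goes back to Enoki \cite{E}, Takegoshi \cite{Ta} and Demailly--Peternell--Schneider \cite{DPS01}; see also Wu \cite{W}. Twisted forms were used to produce sections in \cite{DPS01,V,LP}, under assumptions on the canonical bundle. The boundary integral in Proposition \ref{prop:key} is a twisted version of the Demailly--Nemirovski--Fu--Shaw type functions of \cite{Ko}. Our compatible families are modelled on the $h$-differential forms of Huber--J\"order \cite{HJ}. The Monge--Amp\`ere argument in \S\ref{ss:sing} is adapted from Mourougane's proof of Bogomolov's vanishing theorem \cite{M}.

In \S2 we fix the setting and recall the Bochner identity. In \S3 we construct the logarithmic forms and explain how to pass from forms to sections. The main theorems are proved in \S4. In \S5 we give examples showing that the hypotheses are needed, and discuss what is left open.

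\section{Preliminaries}

\subsection{Notation and basic conventions}
If a Hermitian metric $h$ on $L$ has local weight $\vp$, its curvature is $\Theta_h=\del\delbar\vp$. We write $\nabla=\nabla'+\delbar$ for the Chern connection acting on $L^m$-valued forms. For such forms $u,v$ we put
\[
u^\flat=\overline u\,e^{-m\vp},\qquad \{u,v\}=u\wedge v^\flat .
\]
Thus $u^\flat$ has values in $L^{-m}$, and $\delbar u^\flat=(\nabla'u)^\flat$. For a K\"ahler form $\omega$ we write $\omega^{[j]}=\omega^j/j!$, with $\omega^{[-1]}=0$. The current of integration along a divisor $D$ is $T_D$. Line bundles and divisors are identified with their classes in intersection numbers, and pull-back symbols are often omitted.

\subsection{Standing assumptions and setting}
Except in \S\S\ref{ss:functions}, \ref{ss:sing} and \ref{ss:sa}, we fix a $C^\infty$ metric $h$ on $L\to X$ with $\theta:=\ii\Theta_h\ge0$.

A \emph{test map} for an analytic subset $Z\subset X$ is a holomorphic map $S\to Z$ from a connected compact K\"ahler manifold. We denote it simply by $S$. A morphism $S'\to S$ is a holomorphic map over $Z$. We write $\nd(S)$ for the numerical dimension of the pull-back of $L$, which equals the maximal rank of $\theta$ on $S$. We let $\nd(Z)$ be the maximum of $\nd(S)$ over all test maps. Two facts will be used repeatedly.
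\begin{itemize}
\item[(T1)] Let $S_1,S_2$ be connected compact K\"ahler manifolds mapping to a complex space $W$, with the image of $S_1$ contained in that of $S_2$. Then there is a third such manifold $S$ with maps $S\to S_1$ and $S\to S_2$ over $W$, the first being surjective. Indeed, one resolves a component of $S_1\times_WS_2$ that dominates $S_1$.
\item[(T2)] A morphism $S'\to S$ satisfies $\nd(S')\le\nd(S)$. If it is surjective, then equality holds, and pull-back is injective on $L^m$-valued holomorphic forms.
\end{itemize}

\subsection{Numerical dimension along a divisor}
Let $L$ be nef on a connected compact K\"ahler manifold $(S,\omega)$ of dimension $n$. If a section of $L$ has divisor $\sum a_iY_i$ with $Y_i$ smooth, then
\[
L^{j+1}\cdot\omega^{n-j-1}=\sum_i a_i\,L^j\cdot Y_i\cdot\omega^{n-j-1},
\]
and all terms are non-negative. Hence the divisor is zero if $\nd(S)=0$, and otherwise
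\begin{equation}\label{eq:drop}
\max_i\nd(Y_i)=\nd(S)-1 .
\end{equation}
Applying this to log resolutions of the components of $Z^t$, and using (T1) and (T2), we get $\nd(Z(t))\le\nd(Z)-1$ whenever $Z(t)\ne\emptyset$.

Suppose that $\Phi$ maps a modification of $S$ to a projective variety with an ample divisor $A$, and that $eL-\Phi^*A$ is effective. Replacing one factor at a time gives
\begin{equation}\label{eq:compare}
(\Phi^*A)^a\cdot L^b\cdot\omega^{n-a-b}\le e^a\,L^{a+b}\cdot\omega^{n-a-b}.
\end{equation}
In particular $\kappa(L)\le\nd(L)$.

\subsection{The Bochner identity}
Let $(S,\omega)$ be as above. Let $F$ be a Hermitian line bundle on $S$ with curvature form $\sigma=\ii\Theta_F$, and let $w$ be a smooth $F$-valued $(p,0)$-form. Put $q=n-p$. In an orthonormal coframe in which $\sigma$ has eigenvalues $\lambda_j$, set
\[
\sigma[w]=\sum_{|I|=p}\Bigl(\sum_{j\notin I}\lambda_j\Bigr)|w_I|^2 .
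\]
If $\sigma\geq0$, then $\sigma[w]\ge0$, with equality exactly where $\sigma\wedge w=0$.

Expand $d\{w,\nabla w\}=\{\nabla w,\nabla w\}+(-1)^p\{w,\Theta_F\wedge w\}$ and apply the pointwise Hodge--Riemann relations in bidegrees $(p+1,0)$ and $(p,1)$. The result is
\begin{multline}\label{eq:bochner}
(\ii)^{(p+1)^2}\,d\bigl(\{w,\nabla w\}\wedge\omega^{[q-1]}\bigr)\\
=\bigl(|\nabla'w|^2+|\delbar w\wedge\omega^{[q]}|^2-|\delbar w|^2-\sigma[w]\bigr)\,\omega^{[n]} .
\end{multline}
Integration over $S$ gives the usual formula (cf.\ \cite{DPS01})
\begin{equation}\label{eq:intbochner}
\|\nabla'w\|^2+\|\delbar w\wedge\omega^{[q]}\|^2=\|\delbar w\|^2+\int_S\sigma[w]\,\omega^{[n]} .
\end{equation}
Every $(n,q)$-form is $w\wedge\omega^{[q]}$ for a unique $(p,0)$-form $w$, and $\delbar^*(w\wedge\omega^{[q]})$ is a non-zero constant multiple of $*\nabla'w$.

For a test map $S$ and $m\ge1$, define
\[
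\cP^p_m(S)=\{u\in H^0(S,\Omega^p_S\otimes L^m)\mid\nabla u=0\}.
\]
These spaces do not depend on $\omega$ and are preserved by pull-back.

\begin{lemma}\label{lem:par}
Let $n=\dim S$ and $m\ge1$.\\
$(i)$ A holomorphic $L^m$-valued $p$-form $u$ lies in $\cP^p_m(S)$ if and only if $\theta\wedge u=0$. In particular, multiplication by a section of $L$ maps $\cP^p_m(S)$ to $\cP^p_{m+1}(S)$.\\
$(ii)$ Every class in $H^{n-p}(S,K_S\otimes L^m)$ is represented by $u\wedge\omega^{[n-p]}$ with $u\in\cP^p_m(S)$.\\
$(iii)$ If $p<\nd(S)$, then $\cP^p_m(S)=0$, and hence $H^{n-p}(S,K_S\otimes L^m)=0$. If $p=\nd(S)$, any two elements of $\cP^p_m(S)$ are pointwise linearly dependent.
\end{lemma}

\begin{proof}
Assertion $(i)$ follows from $\nabla^2u=m\Theta_h\wedge u$ and \eqref{eq:intbochner}. For $(ii)$, apply \eqref{eq:intbochner} to the harmonic representative. For $(iii)$, consider a point where $\theta$ has rank $r$, with $\lambda_1,\dots,\lambda_r>0$. There, $\theta\wedge u=0$ means that $u_I=0$ unless $I\supset\{1,\dots,r\}$. Apply this on the open set where the rank is maximal, and use the identity theorem.
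\end{proof}

\section{Preparatory results for the proofs of the main theorems}

\subsection{Logarithmic forms with prescribed residues}
In this subsection $S$ is a test map of dimension $n$, and $t\not\equiv0$ is a section of $L$ on $S$ whose divisor $D=\sum a_iY_i$ has simple normal crossing support $Y$. We write $\tau$ for a local function representing $t$. Fix $k,m\ge1$ and forms $v_i\in\cP^{k-1}_m(Y_i)$ such that $v_i$ and $v_j$ have the same pull-back to $Y_i\cap Y_j$.

A \emph{local extension} of $(v_i)$ is a holomorphic $L^m$-valued form $\widetilde v$ on an open subset of $S$ whose pull-back to each $Y_i$ is $v_i$. Local extensions exist. Indeed, take coordinates with $Y=\{y_1\cdots y_r=0\}$. For non-empty $J\subset\{1,\dots,r\}$, let $v_J$ be the common pull-back of the $v_j$, $j\in J$, to $\bigcap_{j\in J}Y_j$, and let $p_J$ be the coordinate projection onto this intersection. Then $\sum_J(-1)^{|J|+1}p_J^*v_J$ is a local extension.

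If a smooth $(p,0)$-form $\beta$ pulls back to zero on $Y_i$, then its coefficients not involving $dy_i$ vanish along $Y_i$. Therefore, if $\beta$ pulls back to zero on every $Y_i$, then
\begin{equation}\label{eq:bounded}
\frac{d\tau}{\tau}\wedge\beta\ \text{ is bounded, and is holomorphic if $\beta$ is.}
\end{equation}

Consider the following conditions on a holomorphic $L^m$-valued $k$-form $w$ on $S\setminus Y$.
\begin{itemize}
\item[(a)] Near each point of $Y$, the form $w-(d\tau/\tau)\wedge\widetilde v$ extends holomorphically, where $\widetilde v$ is a local extension of $(v_i)$.
\item[(b)] $\theta\wedge w=0$.
\item[(c)] The $L^{-m}$-valued $(0,k)$-form $t\cdot(tw)^\flat$ is $\delbar$-exact on $S$.
\end{itemize}
By \eqref{eq:bounded}, condition (a) does not depend on the choices of $\tau$ and $\widetilde v$. It says that $w$ is logarithmic with residue $a_iv_i$ along $Y_i$. Under (a) and (b) we have $tw\in\cP^k_{m+1}(S)$, so the form in (c) is smooth and $\delbar$-closed.

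\begin{proposition}\label{prop:key}
There is at most one form $w$ satisfying {\rm(a)}, {\rm(b)} and {\rm(c)}. If $k\le\nd(S)$, there is exactly one.
\end{proposition}

\begin{proof}
We may assume $k\le n$. Put $q=n-k$.

\emph{Step 1: uniqueness.} The difference $u$ of two solutions is holomorphic on $S$, and $|t|_h^2u^\flat$ is $\delbar$-exact. Pairing this form with the $\delbar$-closed form $u\wedge\omega^{[q]}$ gives $\int_S|t|_h^2|u|^2\omega^{[n]}=0$. Hence $u=0$.

\emph{Step 2: an approximate solution.} Patch local extensions by a partition of unity to get a smooth $(k-1,0)$-form $\widehat v=\sum\rho_\alpha\widetilde v_\alpha$ on $S$. Put
\[
\psi=\log|t|_h^2,\qquad w_0=\del\psi\wedge\widehat v .
\]
By the Poincar\'e--Lelong formula, as currents,
\begin{equation}\label{eq:w0}
\nabla w_0=b+2\pi\ii\,T_D\wedge\widehat v,\qquad b:=\Theta_h\wedge\widehat v-\del\psi\wedge\nabla\widehat v .
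\end{equation}
The form $b$ is bounded. This follows from \eqref{eq:bounded}, because $\nabla'\widehat v$ pulls back to $\nabla'v_i=0$ on $Y_i$, and because locally $\delbar\widehat v=\sum_\alpha\delbar\rho_\alpha\wedge(\widetilde v_\alpha-\widetilde v_\beta)$.

\emph{Step 3: the boundary term vanishes.} Let $x$ be a smooth $L^m$-valued $(k,0)$-form on $S$, and let $w=w_0+x$. We claim that, with all derivatives and integrals taken on $S\setminus Y$,
\begin{equation}\label{eq:logbochner}
\|\nabla'w\|^2+\|\delbar w\wedge\omega^{[q]}\|^2=\|\delbar w\|^2+m\int\theta[w]\,\omega^{[n]} .
\end{equation}
Take a smooth non-decreasing function $\chi$ that is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$, and put $\chi_R=\chi(\psi+R)$. Multiply \eqref{eq:bochner} by $\chi_R$ and integrate. Since $\nabla w$ is bounded and $\theta[w]\ge0$, it suffices to prove that
\[
\int d\chi_R\wedge\{w,\nabla w\}\wedge\omega^{[q-1]}\longrightarrow0\qquad(R\to\infty).
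\]
The contribution of $\{x,\nabla w\}$ tends to zero, because $|d\psi|$ is integrable and the support of $d\chi_R$ shrinks to $Y$. For the other part, write
\[
\nabla w=\gamma-\del\psi\wedge\nabla\widehat v,\qquad\gamma=\Theta_h\wedge\widehat v+\nabla x ,
\]
where $\gamma$ is smooth on $S$. The term $\{w_0,\del\psi\wedge\nabla\widehat v\}$ contains the factor $\del\psi\wedge\delbar\psi$, so its product with $d\chi_R$ is zero. What remains is
\[
\int\delbar\chi_R\wedge\del\psi\wedge\{\widehat v,\gamma\}\wedge\omega^{[q-1]} .
\]
Now $\delbar\chi_R\wedge\del\psi=\delbar(\chi_R\del\psi)-\chi_R\Theta_h$ converges weakly to $2\pi\ii\,T_D$. The limit of the integral is therefore
\[
2\pi\ii\sum_ia_i\int_{Y_i}\{v_i,\ \Theta_h\wedge v_i+\nabla x\}\wedge\omega^{[q-1]} .
\]
This is zero. Indeed $\Theta_h\wedge v_i=0$, and $\{v_i,\nabla x\}=\pm d\{v_i,x\}$ on $Y_i$ because $\nabla v_i=0$. This proves \eqref{eq:logbochner}.

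\emph{Step 4: correction.} Assume $k\le\nd(S)$, and put
\[
\eta=b^{k,1}\wedge\omega^{[q]},\qquad \eta'=\delbar^*(w_0\wedge\omega^{[q]}).
\]
Both forms are bounded, since $\eta'$ is a constant multiple of $*b^{k+1,0}$. The current $T_D\wedge\widehat v$ is $\delbar$-closed, so $\delbar\eta=0$ by \eqref{eq:w0}. By Lemma \ref{lem:par} $(iii)$ with $p=k-1$, we have $H^{q+1}(S,K_S\otimes L^m)=0$. Also $\eta'$ is $\delbar^*$-closed and orthogonal to the harmonic forms. Let $G$ be the Green operator, and define a $(k,0)$-form $x$ of Sobolev class $W^{1,2}$ by
\[
x\wedge\omega^{[q]}=-\delbar^*G\eta-\delbar G\eta' .
\]
Then $w=w_0+x$ satisfies $\nabla'w=0$ and $\delbar w\wedge\omega^{[q]}=0$ on $S\setminus Y$.

Approximate $x$ in $W^{1,2}$ by smooth forms $x_j$, and apply \eqref{eq:logbochner} to $w_0+x_j$. The left-hand side tends to zero. Hence $\delbar w=0$ and $\theta[w]=0$ on $S\setminus Y$, which gives (b). Moreover,
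\[
w-\frac{d\tau}{\tau}\wedge\widetilde v_\alpha=x+\frac{d\tau}{\tau}\wedge(\widehat v-\widetilde v_\alpha)-\del\vp\wedge\widehat v
\]
is locally $L^2$ by \eqref{eq:bounded}, and is holomorphic outside $Y$. So it extends holomorphically, which gives (a).

\emph{Step 5: normalization.} By Serre duality and Lemma \ref{lem:par} $(ii)$, condition (c) is equivalent to
\[
\int_S\langle u,w\rangle\,|t|_h^2\,\omega^{[n]}=0\qquad\text{for all }u\in\cP^k_m(S).
\]
We achieve this by subtracting from $w$ its orthogonal projection onto $\cP^k_m(S)$ for this weighted inner product. This preserves (a) and (b).
\end{proof}

\subsection{Compatible families of forms}

\begin{definition}
For an analytic subset $Z\subset X$, let $\cF^k_m(Z)$ be the vector space of families $u=(u_S)$, indexed by the test maps for $Z$, such that
\begin{itemize}
\item $u_S\in\cP^k_m(S)$, and $u_S=0$ whenever $\nd(S)<k$;
\item $g^*u_S=u_{S'}$ for every morphism $g\colon S'\to S$.
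\end{itemize}
\end{definition}

By (T1) and (T2), a family is zero as soon as it vanishes on finitely many test maps whose images cover $Z$.

\begin{proposition}\label{prop:growth}
Let $t\in H^0(Z,L)$ be non-zero, with $Z(t)\neq\emptyset$. Then, for $k\ge1$,
\[
\dim\cF^k_m(Z)\ \ge\ \sum_{j=1}^{m-1}\dim\cF^{k-1}_j(Z(t)).
\]
\end{proposition}

\begin{proof}
We first construct a linear map $\Lambda\colon\cF^{k-1}_j(Z(t))\to\cF^k_{j+1}(Z)$. Fix a family $v$ in the source.

Call a test map $S\to Z$ \emph{good} if $t\not\equiv0$ on $S$ and its divisor has simple normal crossing support. The image of a good $S$ lies in $Z^t$. So the components $Y_i$ of the divisor are test maps for $Z(t)$, and the forms $v_{Y_i}$ agree on the intersections. There is a unique form $w_S$ satisfying (a)--(c) for these data. If $\nd(S)\ge k$, this is Proposition \ref{prop:key}. If $\nd(S)<k$, then all $v_{Y_i}$ vanish by \eqref{eq:drop}, and $w_S=0$ is the solution.

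Let $g\colon S'\to S$ be a morphism between good test maps. Each component of the divisor on $S'$ maps into some $Y_i$. Hence the pull-back of a local extension on $S$ is a local extension on $S'$, and $g^*w_S$ satisfies (a). Conditions (b) and (c) are also preserved by pull-back. By uniqueness,
\begin{equation}\label{eq:funct}
g^*w_S=w_{S'} .
\end{equation}

Now let $S$ be any test map. If $t\equiv0$ on $S$, put $u_S=0$. Otherwise choose a modification $\widetilde S\to S$ with $\widetilde S$ good. The holomorphic form $tw_{\widetilde S}$ descends to a form $u_S\in\cP^k_{j+1}(S)$, which is zero if $\nd(S)<k$. By \eqref{eq:funct}, it does not depend on $\widetilde S$.

We check that $g^*u_S=u_{S'}$ for a morphism $g\colon S'\to S$. This is clear if $t\equiv0$ on $S$. Otherwise, by (T1), there is a surjective morphism $S''\to S'$ such that $S''\to S$ lifts to $\widetilde S$. There are two cases.
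\begin{itemize}
\item If $t\not\equiv0$ on $S'$, we may take $S''$ good and mapping also to $\widetilde{S'}$. By \eqref{eq:funct}, both $g^*u_S$ and $u_{S'}$ pull back to $tw_{S''}$.
\item If $t\equiv0$ on $S'$, then $S''$ maps into the zero set of $t$ on $\widetilde S$. By (a), the form $tw_{\widetilde S}$ is locally the sum of $d\tau\wedge\widetilde v$ and a holomorphic multiple of $\tau$. So it pulls back to zero on $S''$.
\end{itemize}
In both cases (T2) gives $g^*u_S=u_{S'}$. We put $\Lambda(v)=(u_S)$. This is linear in $v$, by uniqueness.

It remains to show that the linear map
\[
\bigoplus_{j=1}^{m-1}\cF^{k-1}_j(Z(t))\longrightarrow\cF^k_m(Z),\qquad(v^{(j)})\longmapsto\sum_jt^{m-j-1}\Lambda(v^{(j)}),
\]
is injective. Suppose that a non-zero element is in the kernel, and let $l$ be the largest index with $v^{(l)}\ne0$. On each good $S$,
\[
w_S(v^{(l)})=-\sum_{j<l}t^{\,l-j}w_S(v^{(j)})
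\]
is holomorphic, so its residues $a_iv^{(l)}_{Y_i}$ vanish. As $S$ runs through good resolutions of the components of $Z^t$, the images of the $Y_i$ cover $Z(t)$. Hence $v^{(l)}=0$, a contradiction.
\end{proof}

\subsection{From forms to sections}\label{ss:functions}
No metric is needed in this subsection.

\begin{lemma}\label{lem:kappa}
Let $t\not\equiv0$ be a section of a line bundle $L$ on $X$, and let $k\ge1$. For large $m$, let $N_m\subset H^0(X,\Omega^k_X\otimes L^m)$ be subspaces with $\dim N_m\ge cm^k$, where $c>0$. Fix $0\ne u_0\in N_{m_0}$. Assume that every $u\in N_m$, $m\ge m_0$, has the form
\[
u=\phi\,t^{m-m_0}u_0,\qquad\text{with $\phi$ meromorphic and }d\phi\wedge u_0=0 .
\]
Then $\kappa(L)\ge k$.
\end{lemma}

\begin{proof}
Let $D=\dv t$, and let $D_0$ be the divisorial part of the zero scheme of $u_0$. The functions $\phi$ arising from $N_m$ form a space $E_m$ of dimension at least $cm^k$, and they satisfy $\dv\phi+mD+D_0\ge0$. Let $K$ be the field generated by all the $E_m$. It is finitely generated, being a subfield of the meromorphic function field of $X$. If $\phi_1,\dots,\phi_d\in K$ are algebraically independent, then at a general point $u_0$ is divisible by $d\phi_1\wedge\dots\wedge d\phi_d\neq0$. So $K$ has transcendence degree at most $k$.

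Let $B$ be a smooth projective model of $K$. Replacing $X$ by a modification, and $D,D_0$ by their pull-backs, we obtain a surjection $\Phi\colon X\to B$. Let $D'$ and $D_0'$ be the parts of $D$ and $D_0$ that do not dominate $B$. An element of $K$ has no pole along a divisor dominating $B$. Hence
\[
\dv\phi+mD'+D'_0\ge0\qquad(\phi\in E_m).
\]
Choose an effective very ample divisor $A$ on $B$ with $\Phi^*A\ge D'+D'_0$. Then $E_m\subset H^0(B,(m+1)A)$, which forces $\dim B=k$.

Take $A'\in|2A|$ general, so that $\Phi^*A'$ and $\Phi^*A$ have no common component. Since $h^0(A',(m+1)A|_{A'})=O(m^{k-1})$, for large $m$ some non-zero $\phi\in E_m$ vanishes along $A'$. Then $\dv\phi+mD'+D'_0\ge\Phi^*A'$. As $\Phi^*A'\sim2\Phi^*A$ and $D'_0\le\Phi^*A$, the divisor $mD-\Phi^*A$ is linearly equivalent to an effective one. Thus $\kappa(L)\ge k$.
\end{proof}

\section{Proof of main theorems}

\subsection{Proof of Theorem \ref{thm:chain}}
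Let $t_0,\dots,t_k$ be a complete chain on $X$. If $k=0$, then $L$ is torsion and $\kappa(L)=\nd(L)=0$. Assume $k\ge1$. After replacing $L$ and the $t_i$ by suitable powers, we may assume that all $m_i=1$.

On a test map $S\to Z_k$, the section $t_k$ is either identically zero or nowhere zero. In the second case $\nd(S)=0$, so $\theta=0$ on $S$. By Lemma \ref{lem:par} $(i)$, $t_k^m$ therefore defines a non-zero element of $\cF^0_m(Z_k)$ for every $m\ge1$. Applying Proposition \ref{prop:growth} $k$ times, we obtain
\[
\dim\cF^k_m(X)\ge\binom{m-1}{k}.
\]
A family in $\cF^k_m(X)$ is determined by its member on $X$, so $\dim\cP^k_m(X)\ge\binom{m-1}{k}$. The existence of a non-zero family gives $\nd(L)\ge k$ by definition, and $\nd(L)\le k$ by Lemma \ref{lem:par} $(iii)$. Hence $\nd(L)=k$.

Fix $0\ne u_0\in\cP^k_{m_0}(X)$. For $m\ge m_0$ we have $t_0^{m-m_0}u_0\in\cP^k_m(X)$. By Lemma \ref{lem:par} $(iii)$, each $u\in\cP^k_m(X)$ equals $\phi\,t_0^{m-m_0}u_0$ for a meromorphic function $\phi$. The equation $\nabla u=0$ gives $d\phi\wedge u_0=0$. Lemma \ref{lem:kappa} now yields $\kappa(L)\ge k$. Thus $L$ is abundant, and the chain has length $\nd(L)$.

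The converse is the case $Z=X$ of the following lemma. \qed

\begin{lemma}\label{lem:generic}
If $\kappa(Z,L|_Z)\ge\nd(Z)$ for a non-empty analytic subset $Z$, then there is a complete chain for $L$ on $Z$.
\end{lemma}

\begin{proof}
Put $d=\nd(Z)$. Choose $m$ such that $H^0(Z,L^m)$ defines a map with image of dimension at least $d$, and let ${\rm Bs}$ be its base locus. Choose $t_0,\dots,t_d\in H^0(Z,L^m)$ successively general. Then $t_i$ does not vanish identically on any component of $Z_i$ that is not contained in ${\rm Bs}$. So
\[
Z_i\setminus{\rm Bs}=\{t_0=\dots=t_{i-1}=0\}\setminus{\rm Bs}.
\]
For $i\le d$ this set is non-empty, since $i$ general hyperplanes meet the image of $Z\setminus{\rm Bs}$. By \eqref{eq:drop} we have $\nd(Z_d)=0$, and hence $Z_{d+1}=\emptyset$.
\end{proof}

\subsection{Proof of Corollary \ref{cor:nv}}
In case $(i)$, choose a non-zero section on $Z_i$ as long as $Z_i\ne\emptyset$. The dimension drops at each step, so this produces a complete chain. In case $(ii)$, we have $\nd(Y)\le\nd(L)-1$, so Lemma \ref{lem:generic} gives a complete chain on $Y$. Placing the canonical section of $[D]$ in front of it gives one on $X$. In both cases Theorem \ref{thm:chain} applies. \qed

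\subsection{Proof of Theorem \ref{thm:restr}: abundance}\label{ss:sing}
We prove that $(ii)$ implies $(iii)$. A singular metric may be identically infinite on $Y$, so we replace Proposition \ref{prop:key} by the following injectivity theorem.

\begin{theorem}[{\cite[Theorem 1.3]{GM}}]\label{thm:GM}
Let $(F,h_F)$ and $(L,h)$ be singular Hermitian line bundles with semi-positive curvature on a compact K\"ahler manifold $X$. Assume that $h_F=h^ah_\Delta$, where $a>0$ and $h_\Delta$ is the singular metric of an effective $\mathbb R$-divisor $\Delta$. If $t\not\equiv 0$ is a section of $L$ with $\sup|t|_h<\infty$, then multiplication by $t$ gives an injection
\[
H^q(X,K_X\otimes F\otimes\mathcal I(h_F))\longrightarrow H^q(X,K_X\otimes F\otimes L\otimes\mathcal I(h_Fh))
\]
for every $q$. Here $\mathcal I$ denotes the multiplier ideal.
\end{theorem}

Replace $D$ by $eD$. Put $L=[D]$ and $q=n-k$, and let $t$ be the canonical section. Write the given metric as $h=h_0e^{-\vp}$, with $h_0$ smooth. By Skoda's theorem, the Lelong numbers vanish if and only if $e^{-c\vp}$ is integrable for all $c>0$. By H\"older's inequality, this property is preserved by modifications. We may therefore assume that $Y$ has simple normal crossings. Replacing $\vp$ by $\max(\vp,\log|t|^2_{h_0})$, we may also assume that $|t|_h$ is bounded.

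\emph{Step 1: cohomology on $Y$.} Let $K_Y=(K_X\otimes[Y])|_Y$. By \eqref{eq:drop}, $f(Y)$ has a component $B_0$ of dimension $k-1$. Over a general point of $B_0$, all strata of $Y$ meeting the fibre are smooth over $B_0$. So this fibre $Q$ is a normal crossing space of dimension $q$, and $K_Y|_Q\cong K_Q$. The top direct image commutes with base change, and $H^q(Q,K_Q)\ne0$. Hence the support of $R^qf_*K_Y$ contains $B_0$. By Serre vanishing, for large $m$,
\[
h^q(Y,K_Y\otimes L^m)=h^0(\mathbb P^N,R^qf_*K_Y\otimes\mathcal O(m))\ge cm^{k-1}.
\]

\emph{Step 2: cohomology on $X$.} Apply Theorem \ref{thm:GM} to $(L^m,h^m)$, and to $L^m\otimes[Y]$ with the metric $h^{m+\ve}h_{Y-\ve D}$ for small $\ve>0$. All the multiplier ideals are trivial, by H\"older's inequality. Multiplication by $t$ factors through the inclusions
\[
K_X\otimes L^m\subset K_X\otimes[Y]\otimes L^m\subset K_X\otimes L^{m+1}\subset K_X\otimes[Y]\otimes L^{m+1}.
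\]
So the first two inclusions induce injections on cohomology in every degree. The residue sequence along $Y$ then gives
\[
h^q(X,K_X\otimes L^{m+1})\ge h^q(X,K_X\otimes L^m)+h^q(Y,K_Y\otimes L^m).
\]
Summing over $m$, we get $h^q(X,K_X\otimes L^m)\ge c'm^k$ for large $m$.

\emph{Step 3: holomorphic representatives.} Put $\theta_0=\ii\Theta_{h_0}$. Since the Lelong numbers vanish, Demailly's regularization theorem \cite{De92} gives smooth functions $\vp_j$ decreasing to $\vp$, and numbers $\ve_j\downarrow0$, with
\[
\beta_j:=\theta_0+\ve_j\omega+\ii\del\delbar\vp_j\ge0 .
\]
After subtracting a constant we may assume $\vp_j\le0$. By Yau's theorem \cite{Y}, there are K\"ahler forms
\[
\alpha_j=\theta_0+\ve_j\omega+\ii\del\delbar\rho_j,\qquad\sup\rho_j=0,\qquad\alpha_j^n=c_j\omega^n .
\]
Here $c_j\ge c\,\ve_j^{\,n-k}$, because $\nd(L)=k$. Passing to a subsequence, we may assume that $\rho_j\to\rho$ in $L^1$. By the uniform integrability theorem \cite{Ti}, there is $\delta\in(0,1)$ such that $\int e^{-2\delta\rho_j}\omega^n$ is bounded. Equip $L^m$ with the smooth metric
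\[
h_{m,j}=h_0^m\,e^{-(m-\delta)\vp_j-\delta\rho_j}\ \ge\ h_0^m .
\]
Its curvature form is $\sigma_{m,j}-m\ve_j\omega$, where $\sigma_{m,j}=(m-\delta)\beta_j+\delta\alpha_j$. Below, $C$ denotes constants independent of $j$.

Fix a class in $H^q(X,K_X\otimes L^m)$, and let $u_j\wedge\omega^{[q]}$ be its harmonic representative for $h_{m,j}$. By the Cauchy--Schwarz inequality, a fixed smooth representative has bounded norm for these metrics. So $\|u_j\|_{h_{m,j}}\le C$. We have $\nabla'u_j=0$, and \eqref{eq:intbochner} gives
\begin{equation}\label{eq:small}
\|\delbar u_j\|^2+\int_X\sigma_{m,j}[u_j]\,\omega^{[n]}\le C\ve_j ,
\end{equation}
with norms taken for $h_{m,j}$. By ellipticity of $\delbar$, a subsequence converges in $W^{1,2}$ to a holomorphic form $u$, and $u\wedge\omega^{[q]}$ represents the given class. Do this for a basis of classes for every $m$, along one diagonal subsequence. The limits span spaces $N_m\subset H^0(X,\Omega_X^k\otimes L^m)$ with $\dim N_m\ge c'm^k$ for large $m$.

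\emph{Step 4: the limits are proportional.} Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $\alpha_j$ with respect to $\omega$. The integral of $\lambda_1$ is bounded. So $\lambda_1\le C$ on a set $A_j$ of at least half the volume of $X$. On $A_j$ the Monge--Amp\`ere equation gives
\[
\lambda_k\ge C^{-1}\ve_j^{\,1-1/(q+1)} .
\]
In a coframe diagonalizing $\alpha_j$, we have $\alpha_j[u_j]\ge\lambda_k\sum_{I\ne\{1,\dots,k\}}|(u_j)_I|^2$. Thus \eqref{eq:small} implies
\[
\int_{A_j}\sum_{I\ne\{1,\dots,k\}}|(u_j)_I|^2_{h_0^m}\,\omega^{[n]}\le C\ve_j^{1/(q+1)}\longrightarrow0 .
\]
Consequently, for any two limits $u\in N_m$ and $u'\in N_{m'}$, the $L^1$ norm over $A_j$ of the $2\times2$ minors of $(u,u')$ tends to zero. These minors form a holomorphic section of a vector bundle, and the volumes of the $A_j$ are bounded below. Hence the minors vanish identically, and $u,u'$ are proportional over the meromorphic function field.

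\emph{Step 5: the ratios are first integrals.} Apply \eqref{eq:intbochner} to $tu_j$ with the metric $h_{m+1,j}$. We have $\delbar(tu_j)\wedge\omega^{[q]}=0$, $|t|^2_{h_0}e^{-\vp_j}\le C$ and $\sigma_{m+1,j}\le C\sigma_{m,j}$. So \eqref{eq:small} gives $\|\nabla'(tu_j)\|^2\le C\ve_j$.

The gradients of $\vp_j$ and $\rho_j$ converge in $L^1$, since these functions are uniformly quasi-plurisubharmonic. Passing to subsequences, we may take limits almost everywhere in $\nabla'u_j=0$ and $\nabla'(tu_j)\to0$. With $\vp_0$ a local weight of $h_0$, we get
\[
\del u=\del\bigl(m\vp_0+(m-\delta)\vp+\delta\rho\bigr)\wedge u,\qquad\Bigl(\frac{d\tau}{\tau}-\del(\vp_0+\vp)\Bigr)\wedge u=0 .
\]
Therefore, for every $m$ and every $u\in N_m$, the meromorphic form $\xi=u/t^m$ satisfies the same equation
\[
d\xi=\delta\,\del(\rho-\vp)\wedge\xi\qquad\text{almost everywhere.}
\]
If $\xi=\phi\,\xi_0$ for two such forms, it follows that $d\phi\wedge\xi_0=0$. Together with Step 4, this verifies the hypotheses of Lemma \ref{lem:kappa}. Hence $\kappa(L)=k$. \qed

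\subsection{Proof of Theorem \ref{thm:restr}: semi-ampleness}\label{ss:sa}
The implications $(iv)\Rightarrow(i)\Rightarrow(ii)$ are clear. It remains to deduce $(iv)$ from $(iii)$ when the fibres of $f$ have dimension at most $n-k$. Put $L=[D]$. If $k=n$, then $L|_Y$ is ample, and the last paragraph below applies with $B=X$ and $M=L$. Assume $k<n$.

The general fibres of the Iitaka fibration of $L$ define $(n-k)$-cycles on $X$. Let $B$ be the normalization of the closure of this family in the cycle space. It is compact, because $X$ is K\"ahler \cite{F}, and it is Moishezon of dimension $k$. Let $\Gamma\subset X\times B$ be the graph of the family $(Q_b)_{b\in B}$. The projection $p\colon\Gamma\to X$ is bimeromorphic, and $\pi\colon\Gamma\to B$ is equidimensional with connected fibres.

By \eqref{eq:compare} with $a=k$ and $b=1$, the general cycle has zero intersection with $L\cdot\omega^{n-k-1}$. Since $L$ is nef, every component $Q$ of every cycle in the family satisfies
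\begin{equation}\label{eq:null}
L\cdot Q\cdot\omega^{n-k-1}=0 .
\end{equation}
Hence a cycle that meets $Y$ is contained in $Y$, and $f$ is constant on it. A fibre of $f$ has dimension at most $n-k$, so it supports only finitely many cycles of the family. Thus $p$ is finite over $Y$. As $X$ is normal, $p$ is an isomorphism over a neighborhood of $Y$. We regard $\pi$ as a map on this neighborhood, where $Y=\pi^{-1}(\pi(Y))$.

Next we descend $D$ to $B$. Every component of $Y$ maps onto a prime divisor $P$ of $B$. Near the fibre over a general point of $P$, take the largest $a$ such that $D-a\pi^*P$ is effective. If this difference were non-zero, then by connectedness some component $Q$ of the fibre would meet its support without being contained in it. This contradicts \eqref{eq:null}. So there is an effective $\mathbb Q$-Weil divisor $D_B$ with $D=\pi^*D_B$ over the smooth locus of $B$.

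The divisor $D_B$ is $\mathbb Q$-Cartier. Indeed, given $b\in\pi(Y)$, choose a $k$-dimensional germ of a submanifold of $X$ meeting $\pi^{-1}(b)$ in an isolated point. It is finite over $(B,b)$, and the norm of a local equation of $D$ is a local equation of a multiple of $D_B$. Choose $r>0$ with $rD_B$ Cartier, and put $M=[rD_B]$. By equidimensionality, $p^*L^r\cong\pi^*M$.

Let $V\subset\pi(Y)$ be irreducible of dimension $d\geq 1$, and let $\widetilde V$ be a component of $\pi^{-1}(V)$ that dominates $V$. Then $\dim\widetilde V=d+n-k$, so $\dim f(\widetilde V)\ge d$ and $L^d\cdot\widetilde V\cdot\omega^{n-k}>0$. The projection formula gives $M^d\cdot V>0$. By the Nakai--Moishezon criterion for Moishezon spaces \cite[Theorem 3.11]{Kol}, $M$ is ample on $\pi(Y)$.

Thus $M=[E]$ for an effective Cartier divisor $E$ on $B$ such that $M|_E$ is ample. For large $j$, the maps $H^1(B,M^{j-1})\to H^1(B,M^j)$ are surjective, and so they are eventually bijective. Then all sections of $M^j|_E$ extend to $B$. Hence $M^j$ is globally generated for large $j$, and so is the corresponding power of $L$. \qed

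\section{Examples and discussions}

\subsection{Examples}
Semi-positivity cannot be replaced by nefness, in any positive numerical dimension. Let $A$ be an abelian variety of dimension $k$, and let
\[
0\to\mathcal O_A\to V\to\mathcal O_A^{\oplus k}\to0
\]
be the extension given by a basis of $H^1(A,\mathcal O_A)$. On $X=\mathbb P(V)$, the line bundle $L=\mathcal O(1)$ is nef with $\nd(L)=k$. It is associated with the divisor $Y=A\times\mathbb P^{k-1}$, on which it is globally generated, so it has a complete chain. However, $X\setminus Y$ is the universal vector extension of $A$, which has no non-constant regular function. Hence $\kappa(L)=0$. By Theorem \ref{thm:restr}, every closed positive current in $c_1(L)$ has a positive Lelong number somewhere. For $k=1$ this is the example of \cite[Example 1.7]{DPS94}.

Reducible subsets cannot be omitted from Corollary \ref{cor:nv} $(i)$. Blow up three smooth points of a triangle in $\mathbb P^2$ on each of its sides, in such a way that the strict transform $Y$ has a unitary flat, non-torsion normal bundle. Then $L=K_X^{-1}=[Y]$ is semi-positive \cite{Ko23}, with $\kappa(L)=0$ and $\nd(L)=1$. An irreducible curve of $L$-degree zero is a smooth rational curve, by adjunction and the Hodge index theorem. So a positive power of $L$ has a non-zero section on every irreducible subvariety. The obstruction to abundance appears only on the whole cycle $Y$.

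Finally, the conclusion of Theorem \ref{thm:chain} cannot be improved to semi-ampleness. Zariski's nef and big line bundle on a twelve-point blow-up of $\mathbb P^2$ is semi-positive \cite{Ko15}. It is abundant, so it has a complete chain, but it is not semi-ample.

\subsection{Connection with the abundance conjecture}
For projective $X$ and $L=K_X$ or $L=K_X^{-1}$, a nef and abundant $L$ is semi-ample by Kawamata's theorem \cite[Theorems 1.1 and 6.1]{Ka}. Thus, if $X$ has a K\"ahler metric with semi-negative (resp.\ semi-positive) Ricci curvature, then $K_X$ (resp.\ $K_X^{-1}$) is semi-ample if and only if it has a complete chain. Theorem \ref{thm:chain} shows that the step from non-vanishing to abundance needs only the curvature condition, provided that non-vanishing is known along one chain. The canonical bundle is not used in that step.

\subsection{The non-torsion case}
If a semi-positive line bundle is not abundant, every attempt to build a chain stops at an analytic subset on which no positive power has a non-zero section. For an effective divisor of numerical dimension one, \cite[Theorem 1.1]{Ko} describes a neighborhood of this subset: the bundle is unitary flat there. We do not obtain a corresponding description in higher numerical dimension. Our method would require twisting by flat line bundles that are defined only near the subset, whereas Proposition \ref{prop:key} uses Hodge theory on the whole of $S$.

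\end{document}
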